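\documentclass[onecolumn,amsmath,amssymb]{revtex4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Dynamical Upper Bounds for the Fibonacci Hamiltonian in an Arbitrary Background}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that adding a Fibonacci potential slows down transport for every discrete one-dimensional Schr\"odinger operator. For any background potential, any coupling $\lambda>0$, and almost every phase, all moments of the position operator grow with exponents strictly below one. For moments of order less than one, the exponents are $O(1/\log\lambda)$, uniformly in the background. For periodic backgrounds, and for a class of quasi-periodic ones, bounds of both kinds hold for every phase and uniformly in the order of the moment. In the periodic case the bound is explicit and asymptotically optimal at large coupling. The proofs use no trace map.
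\end{abstract}

\maketitle

\section{\label{Sec1}Introduction}

A wavepacket moves ballistically in a periodic chain and stays localized in a random one. Quasicrystals fall between these cases, and the Fibonacci Hamiltonian \cite{kkt} is their standard model. Abe and Hiramoto predicted that its transport exponents are of order $1/\log\lambda$ when the coupling $\lambda$ is large \cite{ah}. Damanik and Tcheremchantsev proved an upper bound of this order for $\lambda\ge8$ \cite{DT}.

Much more is known today. The exponent of the fastest part of the wavepacket has been determined asymptotically at large coupling \cite{DT08}, estimated at small coupling \cite{DG}, and expressed through multipliers of periodic orbits at every coupling \cite{DGY}. There are extensions to other Sturmian frequencies at large coupling \cite{DGLQ,Cao}. All of this work rests on the trace map, which encodes the exact self-similarity of the potential.

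That structure is lost when a second potential $W$, a background, is added. For periodic $W$, Damanik, Fillman, and Gohlke showed that the spectrum remains a Cantor set of zero measure \cite{DFG}, but we know of no earlier sub-ballistic bound on the transport exponents for general periodic $W$. A random potential, in contrast, is known to localize in any bounded background \cite{GK}. There one has an independent random variable at each site, whereas the Fibonacci potential has only its phase.

In this paper we show that the phase is enough. Our main result, Theorem~\ref{main2}, gives sub-ballistic transport at every coupling, and the Abe--Hiramoto upper bound for moments of order less than one, with no assumption on $W$. Theorem~\ref{main3} controls the whole wavepacket, for every phase, when $W$ is periodic or is a trigonometric polynomial sampled along a Diophantine rotation. Its case $W=0$ already improves the bound of \cite{DT} and extends it to all $\lambda>0$. Both results come from an inequality that compares two potentials differing by one exchange $01\leftrightarrow10$, and in which the background does not appear.

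Section~\ref{Sec2} defines the transport exponents, and Section~\ref{Sec3} proves a general upper bound for them. The results on the Fibonacci model are stated in Section~\ref{Sec4} and proved in Sections~\ref{Sec5}--\ref{Sec7}.

\section{\label{Sec2}Transport Exponents}

Let $V:\Z\to\R$ be any sequence, bounded or not. The operator
\begin{equation}\label{oper}
[H\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
\end{equation}
is self-adjoint in $\ell^2(\Z)$ on the domain of $V$. For the initial state $\delta_0$, put
$$
a(n,T)=\frac2T\int_0^\infty e^{-2t/T}|\langle\delta_n,e^{-itH}\delta_0\rangle|^2\,dt,
\qquad P(N,T)=\sum_{|n|>N}a(n,T).
$$
For $p>0$, the moments are
\begin{equation}\label{mom}
\langle|X|^p\rangle(T)=\sum_n|n|^pa(n,T)=\int_0^\infty pN^{p-1}P(N,T)\,dN,
\end{equation}
and the \textit{upper transport exponent} is
$$
\beta^+(p)=\limsup_{T\to\infty}\frac{\log\langle|X|^p\rangle(T)}{p\log T}.
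$$
The lower exponent $\beta^-(p)$ is the corresponding $\liminf$. Both are non-decreasing in $p$. Their limits $\alpha_l^\pm$ as $p\to0$ and $\alpha_u^\pm$ as $p\to\infty$ are the spreading rates of the bulk and of the fastest part of the wavepacket \cite{GKT}. When $V$ depends on a phase $\theta\in[0,1)$, we write $\bar\beta^\pm(p)$ for the exponents of the $\theta$-averaged moments.

Lower bounds follow from continuity of the spectral measure of $\delta_0$: if this measure is not carried by a set of zero $s$-dimensional Hausdorff measure, then $\beta^-(p)\ge s$ for all $p$ \cite{gcl}. In the other direction, Killip, Kiselev, and Last showed how to confine a portion of the wavepacket \cite{KKL}. The entire wavepacket can be controlled through transfer matrices at complex energies \cite{DT,DT08}, eigenvalue spacings \cite{BLS}, or finite-volume Green functions \cite{JLiu}.

\section{\label{Sec3}Crossing Times and Upper Bounds for Transport Exponents}

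We need an upper bound that keeps track of the spectral weight of each energy. Consider the equation
\begin{equation}\label{eve}
u(n+1)+u(n-1)+V(n)u(n)=zu(n).
\end{equation}
Let $D_z(i,\cdot)$ be the solution with $D_z(i,i)=0$ and $D_z(i,i+1)=1$. For $j>i$, $D_z(i,j)$ is the characteristic polynomial of $H$ restricted to $[i+1,j-1]$. For $E\in\R$ and a finite set $I\subset\Z$, define the \textit{crossing time}
$$
\tau(E,I)=\Big(\sum_{i,j\in I,\ i<j}D_E(i,j)^2\Big)^{1/2}.
$$
For an interval, this is the Hilbert--Schmidt norm of the variation of parameters operator. It was used to relate length and time scales in \cite{KKL}, building on \cite{JL}. It increases with $I$, equals $1$ on two adjacent sites, and depends only on the values of $V$ strictly between $\min I$ and $\max I$.

Write $\|u\|_I^2=\sum_{n\in I}|u(n)|^2$. If $u,w$ solve \eqref{eve}, with Wronskian $[u,w]=u(n)w(n+1)-u(n+1)w(n)$, then $u(i)w(j)-u(j)w(i)=[u,w]D_z(i,j)$. Lagrange's identity gives
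\begin{equation}\label{lag}
|[u,w]|^2\sum_{i,j\in I,\ i<j}|D_z(i,j)|^2=\|u\|_I^2\|w\|_I^2-|\langle u,w\rangle_I|^2.
\end{equation}
This has two consequences. First, let $Q_I$ be the $2\times2$ matrix of the form $u\mapsto\|u\|_I^2$ on real solutions at energy $E$, in coordinates $(u(n),u(n+1))$. Then $\tau(E,I)=\sqrt{\det Q_I}$, and Minkowski's determinant inequality yields
\begin{equation}\label{super}
\tau(E,I\cup J)\ge\tau(E,I)+\tau(E,J)\qquad\text{if } I\cap J=\emptyset.
\end{equation}
Second, $D_z(i,j)$ has only real zeros, so $|D_{E+i\eta}(i,j)|\ge|D_E(i,j)|$. Hence any two solutions at $z=E+i\eta$ obey
\begin{equation}\label{wr}
|[u,w]|\,\tau(E,I)\le\|u\|_I\|w\|_I.
\end{equation}

Let $G(z)=\langle\delta_0,(H-z)^{-1}\delta_0\rangle$. For $\eta>0$, let $\mu_\eta$ be the probability measure $\pi^{-1}\im G(E+i\eta)\,dE$.

\begin{theorem}\label{main1}
Let $V$ be arbitrary and let $I_1,\dots,I_M\subset[1,N]$ be disjoint intervals. Then
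\begin{equation}\label{gen}
\sum_{n>N}a(n,T)\le\int_\R\prod_{j=1}^M\Big(1+\frac{4\tau(E,I_j)^2}{T^2}\Big)^{-1}d\mu_{1/T}(E),
\end{equation}
and likewise on the negative half-line. In particular, if $\tau(E,I)\ge T$ for all $E$ and all intervals $I$ of $L$ sites, then $P(N,T)\le10\cdot5^{-N/L}$.
\end{theorem}

\pf Let $\eta=1/T$, $z=E+i\eta$, and $\psi=(H-z)^{-1}\delta_0$. Then $\eta\|\psi\|^2=\im G(z)$, and Parseval's identity gives $a(n,T)=\frac\eta\pi\int|\psi(n)|^2dE$. On $n\ge0$, $\psi$ agrees with a solution $u$ of \eqref{eve}. Let $w\neq0$ be a solution that is square-summable at $-\infty$. Summation by parts shows that
$$
\im\big(u(n)\overline{u(n+1)}\big)=\eta\|u\|^2_{(n,\infty)},\qquad
\im\big(\overline{w(n)}w(n+1)\big)=\eta\|w\|^2_{(-\infty,n]}.
$$
Therefore
$$
|[u,w]|\ge|u(n)w(n)|\;\im\Big(\frac{w(n+1)}{w(n)}-\frac{u(n+1)}{u(n)}\Big)
\ge2\eta\|u\|_{(n,\infty)}\|w\|_{(-\infty,n]}.
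$$
For $I=[l,n]$, \eqref{wr} now gives $\|u\|_I\ge2\eta\tau(E,I)\|u\|_{(n,\infty)}$, that is,
$$
\|u\|^2_{(n,\infty)}\le\big(1+4\eta^2\tau(E,I)^2\big)^{-1}\|u\|^2_{[l,\infty)}.
$$
Apply this to each $I_j$ and integrate in $E$ to get \eqref{gen}. For the last assertion, use $\lfloor N/L\rfloor$ intervals on each side. \epf

By \eqref{super}, an interval of $2\lceil T\rceil$ sites always has $\tau\ge T$. We thus recover the ballistic bound
\begin{equation}\label{ball}
P(N,T)\le10\cdot5^{-N/(4T)}\qquad(T\ge1).
\end{equation}
We also need a form of the Weyl disk estimate. It says that $\mu_\eta$ is insensitive to the potential beyond intervals that take time $1/\eta$ to cross.

\begin{lemma}\label{weyl}
Suppose that $V'=V$ on $[-L,L]$ and that $\tau(E,[1,L])$ and $\tau(E,[-L,-1])$ are at least $1/\eta$. Then the corresponding Green functions obey $\im G(E+i\eta)\le3\,\im G'(E+i\eta)$.
\end{lemma}

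\pf Define $\psi,\psi'$ as in the previous proof. Their equations at $n=0$ give
$$
G-G'=\sum_\pm\big(\psi(0)\psi'(\pm1)-\psi(\pm1)\psi'(0)\big).
$$
Up to sign, the two terms are Wronskians. Apply \eqref{wr} on $[1,L]$ and on $[-L,-1]$, and then the Cauchy--Schwarz inequality, to get
$$
|G-G'|\le\eta\|\psi\|\|\psi'\|=(\im G\;\im G')^{1/2}.
$$
So $y=\im G/\im G'$ satisfies $|y-1|\le\sqrt y$, whence $y<3$. \epf

\section{\label{Sec4}The Fibonacci Hamiltonian in a Background}

Let $\varphi=(1+\sqrt5)/2$ and $\omega=1/\varphi$. From now on the potential in \eqref{oper} is
$$
V(n)=W(n)+\lambda v_\theta(n),\qquad v_\theta(n)=\chi_{[1-\omega,1)}(n\omega+\theta\bmod1),
$$
where $\lambda>0$ and $W:\Z\to\R$ does not depend on $\theta$. A subscript $\theta$ indicates the dependence of a quantity on the phase.

For $W=0$ the following is known. All transport exponents are positive \cite{DKL}, and at $\theta=0$ one has $\alpha_l^-\ge c/\log\lambda$ for large $\lambda$ \cite{KKL}. The upper bound of \cite{DT}, for $\theta=0$ and $\lambda\ge8$, is
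\begin{equation}\label{dt}
\alpha_u^+\le\frac{2\log\varphi}{\log\xi(\lambda)},\qquad
\xi(\lambda)=\frac{\lambda-4+\sqrt{(\lambda-4)^2-12}}2.
\end{equation}
Moreover, $\alpha_u^\pm\log\lambda\to2\log\varphi$ as $\lambda\to\infty$ \cite{DT08}, and $\alpha_u^\pm\ge1-c\lambda^2$ for small $\lambda$ \cite{DG}. For all $\lambda$ and $\theta$, $\alpha_u^\pm$ equals $\log\varphi$ divided by the infimum of the unstable Lyapunov exponents of periodic orbits of the trace map \cite{DGY}.

Our main result allows any $W$. It may be unbounded and may depend on $\lambda$.

\begin{theorem}\label{main2}
The estimate
\begin{equation}\label{tail}
\int_0^1P_\theta(N,T)\,d\theta\le C\Big(\frac{T^\gamma}N\Big)^r
\qquad\text{for all } W:\Z\to\R \text{ and } N,T\ge1
\end{equation}
holds in each of the following cases.

{\rm(i)} $\lambda>0$, $r=\frac12$, and $\gamma<1$ and $C$ are suitable constants depending only on $\lambda$.

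{\rm(ii)} $\lambda>1$, $r\in[\frac12,1)$, and $\gamma=\dfrac{C_*}{(1-r)\log\lambda}$, where $C_*$ is an absolute constant and $C$ depends only on $r$.

Consequently, for every $W$, every $\lambda>0$, and almost every $\theta$,
\begin{equation}\label{cons}
\beta^+(p)<1\quad(p>0),\qquad\quad
\beta^+(p)\le\frac{2C_*}{(1-p)\log\lambda}\quad(0<p<1,\ \lambda>1).
\end{equation}
The same bounds hold for $\bar\beta^+(p)$, and for every $p>0$,
\begin{equation}\label{limit}
\lim_{\lambda\to\infty}\ \sup_W\ \bar\beta^+(p)=\max\{0,\,1-1/p\}.
\end{equation}
\end{theorem}

\noindent\textit{Remarks.} (a) Some phases must be excluded, since $W=-\lambda v_0$ and $\theta=0$ give the free operator. By \eqref{limit}, the threshold $p=1$ is sharp for the phase average.\\[1mm]
(b) Apply the theorem to $W$ and to its shift, and use the result of \cite{gcl} quoted in Section~\ref{Sec2}. It follows that for every $W$ and almost every $\theta$, all spectral measures are carried by a set of Hausdorff dimension at most $\gamma$. This number can be taken below one for every $\lambda>0$, and $O(1/\log\lambda)$ for large $\lambda$.\\[1mm]
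(c) The theorem gives no bound below one on $\alpha_u^+$. We do not know whether such a bound holds for every $W$ and almost every $\theta$.
\medskip

For structured backgrounds we can bound $\alpha_u^+$, and for every phase. Let $x(\lambda)$ be the positive root of
\begin{equation}\label{cubic}
x^3=\sqrt{4+\lambda^2}\;x+1,\qquad\text{and put}\qquad
\alpha(\lambda)=\frac{\log\varphi}{\log x(\lambda)}.
\end{equation}
Since $\varphi^3=2\varphi+1$, we have $\alpha(\lambda)<1$ for all $\lambda>0$. Call $y\in\R^{d+1}$ Diophantine if $\mathrm{dist}(j\cdot y,\Z)\ge c|j|^{-c'}$ for some $c,c'>0$ and all $j\in\Z^{d+1}\setminus\{0\}$.

\begin{theorem}\label{main3}
Let $\lambda>0$ and let $\theta$ be arbitrary.

{\rm(i)} If $W$ has period $q$, then for $N,T\ge1$,
$$
P_\theta(N,T)\le10\exp\Big(-\frac N{60\,q^2\,T^{\alpha(\lambda)}}\Big).
$$
In particular, $\beta^+(p)\le\alpha_u^+\le\alpha(\lambda)$ for all $p>0$.

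{\rm(ii)} Let $W(n)=f(\zeta+n\nu)$, where $f$ is a real trigonometric polynomial on $\T^d$, $\zeta\in\T^d$, and $(\omega,\nu)$ is Diophantine. Then, with $\kappa>0$ depending only on $\nu$,
$$
\alpha_u^+\le\big[1+\kappa\big(\alpha(\lambda)^{-1}-1\big)\big]^{-1}.
$$
This bound is less than one, and it is $O(1/\log\lambda)$ as $\lambda\to\infty$.
\end{theorem}

\noindent\textit{Remarks.} (a) The exponent in (i) depends on neither the period nor the size of $W$. It is smaller than the bound \eqref{dt}, because $x(\lambda)^2>\lambda>\xi(\lambda)$. At $\lambda=8$ it is below $0.448$, while \eqref{dt} gives about $0.876$.\\[1mm]
(b) We have $\alpha(\lambda)\log\lambda\to2\log\varphi$ as $\lambda\to\infty$, and $1-\alpha(\lambda)\asymp\lambda^2$ as $\lambda\to0$. By \cite{DT08,DG}, neither the constant $2\log\varphi$ nor the power $\lambda^2$ can be improved.\\[1mm]
(c) For $W=0$ the formula of \cite{DGY} is exact, and (i) is an explicit estimate of it. The advance over \cite{DGY} lies in the presence of $W$.

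\section{\label{Sec5}Flips}

A \textit{flip} at $n$ adds $\lambda(\delta_n-\delta_{n+1})$ to the potential. The next lemma shows that \eqref{super} cannot be close to an equality, for two pieces with similar crossing times, both before and after a flip between them.

\begin{lemma}\label{flip}
Let $V'=V+\lambda(\delta_n-\delta_{n+1})$ on a finite interval $\Lambda$. Let $I_-\subset\Lambda_-=\Lambda\cap(-\infty,n]$ and $I_+\subset\Lambda_+=\Lambda\cap(n,\infty)$ be intervals of at least two sites, and put $I=I_-\cup I_+$. Write $\tau(\cdot)$ for the crossing times of $(V,E)$ and $\tau'(\cdot)$ for those of $(V',E')$. Then
$$
\tau(I)\,\tau'(I)\ge\frac{4+\lambda^2}{\Theta^2}\,\tau(I_-)\,\tau(I_+),\qquad
\Theta=1+|E-E'|\,\frac{\tau(\Lambda)\,\tau'(\Lambda)}{\min_\pm\tau'(I_\pm)}.
$$
\end{lemma}

\pf First let $E'=E$, and use the coordinates $(u(n),u(n+1))$. On $\Lambda_\pm$, the solution for $V'$ with data $y\in\R^2$ agrees with the solution for $V$ with data $A_\pm y$, where
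$$
A_-=\begin{pmatrix}1&0\\ \lambda&1\end{pmatrix},\qquad
A_+=\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix}.
$$
The matrix $M=A_-A_+^{-1}$ has trace $2+\lambda^2$, whatever $V$ and $E$ are. Its larger eigenvalue $\varrho$ thus satisfies $\varrho+\varrho^{-1}=2+\lambda^2$.

Put $\tau_\pm=\tau(I_\pm)$ and write $Q_{I_\pm}=\tau_\pm R_\pm^{\top}R_\pm$ for the potential $V$, with $R_\pm\in\mathrm{SL}(2,\R)$. With $Y=R_-R_+^{-1}$,
$$
\tau(I)^2=\det\big(\tau_-Y^\top Y+\tau_+\mathrm{Id}\big)
=\tau_-^2+\tau_+^2+\tau_-\tau_+\big(\|Y\|^2+\|Y\|^{-2}\big)
\ge\tau_-\tau_+\big(\|Y\|+\|Y\|^{-1}\big)^2.
$$
For $V'$ we replace $R_\pm$ by $R_\pm A_\pm$, so $Y$ becomes $Y'=R_-MR_+^{-1}$. Since $Y'Y^{-1}$ is conjugate to $M$ and $\|Y^{-1}\|=\|Y\|$, we have $\|Y\|\|Y'\|\ge\varrho$. Hence
$$
\big(\|Y\|+\|Y\|^{-1}\big)\big(\|Y'\|+\|Y'\|^{-1}\big)\ge\varrho+\varrho^{-1}+2=4+\lambda^2,
$$
which proves the case $E'=E$.

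In general, let $u,u'$ be real solutions for $V'$ at the energies $E,E'$, with the same data at $n,n+1$. Variation of parameters gives
$$
u'(j)=u(j)+(E'-E)\sum_{n<i<j}D_E(i,j)u'(i),\qquad j\in\Lambda_+.
$$
The values $D_E(i,j)$ occurring here are the same for $V$ and $V'$. Thus
$$
\|u\|_{I_+}\le\|u'\|_{I_+}+|E-E'|\,\tau(\Lambda)\|u'\|_{\Lambda_+}.
$$
For $(V',E')$, the two eigenvalues of $Q_{\Lambda_+}$ relative to $Q_{I_+}$ are at least one, and their product is $\tau'(\Lambda_+)^2/\tau'(I_+)^2$. So $\|u'\|_{\Lambda_+}\le\|u'\|_{I_+}\tau'(\Lambda)/\tau'(I_+)$, and therefore $\|u\|_{I_+}\le\Theta\|u'\|_{I_+}$. The same holds on $I_-$. Taking determinants, we see that the crossing time of $I$ for $(V',E)$ is at most $\Theta^2\tau'(I)$. Now apply the first case. \epf

The number $2+\lambda^2$ is the commutator trace that underlies the invariant of the Fibonacci trace map \cite{kkt,su}. Comparing the potentials on the two sides of a discontinuity of the sampling function is an idea that Damanik and Killip used to exclude absolutely continuous spectrum \cite{DK}.

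Changing the phase produces flips. Indeed, $v_\theta(n)=\lfloor(n+1)\omega+\theta\rfloor-\lfloor n\omega+\theta\rfloor$, so for $0<\theta'-\theta<1$,
\begin{equation}\label{phason}
v_{\theta'}-v_\theta=\sum_{n\in\mathcal F}(\delta_n-\delta_{n+1}),\qquad
\mathcal F=\{n:\ -(n+1)\omega\in(\theta,\theta']+\Z\}.
\end{equation}
We use two classical properties of the golden mean.

\noindent(G1) $\mathrm{dist}(j\omega,\Z)>1/(3|j|)$ for $j\neq0$.

\noindent(G2) Any $M$ consecutive multiples of $\omega$ cut the circle into arcs of length less than $2/M$.

\noindent The second follows from the three-distance theorem. With $F_0=1$, $F_1=2$, and $F_{k+1}=F_k+F_{k-1}$, the longest arc has length $\varphi^{-k}$ when $F_k\le M<F_{k+1}$, and $F_{k+1}\le2\varphi^k$.

By (G1), distinct points of $\mathcal F$ are more than $1/(3(\theta'-\theta))$ apart. By (G2), $\mathcal F$ meets every interval of at least $2/(\theta'-\theta)$ sites.

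\section{\label{Sec6}Arbitrary Backgrounds}

At a fixed energy, Lemma~\ref{flip} implies that a long interval can be crossed quickly for only a few phases. This alone is not enough, because the spectral measure might move with the phase and follow the exceptional energies. Lemma~\ref{weyl} limits such motion. We combine the two facts in an induction on scales, a device familiar from random operators \cite{FS}.

Fix integers $B\ge20$ and $m\ge1$ and a number $g>0$ such that
\begin{equation}\label{par}
(2+g)\Big(1+\frac{(3+g)^2}m\Big)\le\sqrt{4+\lambda^2}.
\end{equation}
Put $K=B+g$ and $L_k=2B^k$. For $t,\eta>0$, define
$$
Z_\theta(I,t,\eta)=\{E:\ \tau_\theta(E',I)\le t\text{ for some }E'\in[E-\eta,E+\eta]\},
$$
$$
\Pi_k(t)=\sup_I\int_0^1\mu_{\theta,K/t}\big(Z_\theta(I,t,K/t)\big)\,d\theta,
$$
where the supremum is over all intervals of $L_k$ sites.

For $\eta'>\eta$, the measure $\mu_{\eta'}$ is the convolution of $\mu_\eta$ with the Cauchy distribution of width $\eta'-\eta$. That distribution gives mass $\frac12$ to $[\eta-\eta',\eta'-\eta]$, so $\mu_\eta(Z(I,t,\eta))\le2\mu_{\eta'}(Z(I,t,\eta'))$. For an interval $I$ of $L_k$ sites we obtain
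\begin{equation}\label{mono}
\int_0^1\mu_{\theta,\eta}\big(Z_\theta(I,t,\eta)\big)\,d\theta\le2\,\Pi_k(t)\qquad\text{whenever }\eta\le K/t.
\end{equation}

\begin{lemma}\label{step}
Let $C_0=21600$. For all $k\ge0$ and $t>0$,
$$
\Pi_{k+1}(t)\le\frac{C_0m}B\,\Pi_k(b')+2(B+2)\,\Pi_k(b),\qquad
b=\frac tK,\quad b'=\Big(1+\frac{3g}{2B}\Big)b.
$$
\end{lemma}

\pf Write $L=L_k$, $\eta=K/t=1/b$, and $\rho=1/(100L)$. Note that $b<b'\le t$. Split an interval $J$ of $BL$ sites into consecutive blocks $I_1,\dots,I_B$ of $L$ sites, and put $I_{-1}=[-L,-1]$ and $I_0=[1,L]$. We must estimate the measure, with respect to $d\mu_{\theta,\eta}(E)\,d\theta$, of the set of pairs $(\theta,E)$ with $E\in Z_\theta(J,t,\eta)$.

By \eqref{mono}, the pairs with $E\in Z_\theta(I_i,b,\eta)$ for some $-1\le i\le B$ contribute at most $2(B+2)\Pi_k(b)$. Fix $E$, and let $S$ be the set of the remaining phases with $E\in Z_\theta(J,t,\eta)$. It is a finite union of arcs. For $\theta\in S$, choose $E_\theta\in[E-\eta,E+\eta]$ so that
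\begin{equation}\label{inS}
\tau_\theta(E_\theta,J)\le(B+g)b.\qquad\text{Also}\quad
\tau_\theta(E',I_i)>b\quad\text{for all } i \text{ and } |E'-E|\le\eta.
\end{equation}

\textit{Step 1: $S$ is sparse.} Let $\theta,\theta'\in S$ satisfy $0<\theta'-\theta\le2\rho$ and $|E_\theta-E_{\theta'}|\le\eta/m$. We claim that $\theta'-\theta<3/(BL)$.

Otherwise $\theta'-\theta\ge2/((B-2)L)$, so the set $\mathcal F$ in \eqref{phason} has a point in some $I_i$ with $2\le i\le B-1$. Its other points are more than $16L$ away. The two potentials therefore differ by exactly one flip on $\Lambda=I_{i-1}\cup I_i\cup I_{i+1}$. Let $I=I_{i-1}\cup I_{i+1}$. By \eqref{super} and \eqref{inS}, both $(\theta,E_\theta)$ and $(\theta',E_{\theta'})$ satisfy
$$
\tau(\Lambda)\le(3+g)b,\qquad\tau(I)\le(2+g)b,\qquad\tau(I_{i\pm1})>b.
$$
Lemma~\ref{flip} applies with $\Theta\le1+(3+g)^2/m$ and gives $(2+g)^2\Theta^2>4+\lambda^2$. This contradicts \eqref{par} and proves the claim.

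Divide $[E-\eta,E+\eta]$ into $2m$ equal parts and sort the phases according to the part containing $E_\theta$. The claim shows that, for every $\theta_0$,
\begin{equation}\label{sparse}
\big|S\cap[\theta_0-\rho,\theta_0+\rho]\big|\le\frac{6m}{BL}=\frac{600\,m\rho}B.
\end{equation}

\textit{Step 2: Phases near $S$ have many fast blocks.} Let $\theta\in S$. The numbers $\tau_\theta(E_\theta,I_i)-b$, $1\le i\le B$, are positive and their sum is at most $gb$. So at least $B/3$ of these blocks have $\tau_\theta(E_\theta,I_i)\le b'$.

If $|\theta'-\theta|\le\rho$, the flips between $\theta$ and $\theta'$ are more than $33L$ apart. They affect at most $2(B/33+1)\le B/6$ blocks of $J$. Hence
$$
n(\theta'):=\#\{1\le i\le B:\ E\in Z_{\theta'}(I_i,b',\eta)\}\ge B/6.
$$

\textit{Step 3: Comparison of spectral weights.} The potential on $[-L,L]$ changes only at the phases $-j\omega$ with $-L\le j\le L+1$. By (G1), these are more than $1/(9L)>2\rho$ apart. Given $\theta\in S$, we therefore have $v_{\theta'}=v_\theta$ on $[-L,L]$ for all $\theta'$ in one of the intervals $(\theta-\rho,\theta)$ and $(\theta,\theta+\rho)$. For these $\theta'$, Lemma~\ref{weyl} applies, by \eqref{inS} with $i=-1,0$. Together with Step~2 this gives, at $z=E+i\eta$,
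$$
\im G_\theta(z)\le\frac{18}{\rho B}\int_{\theta-\rho}^{\theta+\rho}n(\theta')\,\im G_{\theta'}(z)\,d\theta'.
$$
Integrate over $S$, exchange the integrals, and use \eqref{sparse}:
$$
\int_S\im G_\theta(z)\,d\theta\le\frac{10800\,m}{B^2}\int_0^1n(\theta')\,\im G_{\theta'}(z)\,d\theta'.
$$
Finally, integrate with respect to $dE/\pi$ and apply \eqref{mono} to each of the $B$ blocks counted by $n(\theta')$. The result is at most $C_0mB^{-1}\Pi_k(b')$. \epf

\noindent\textit{Proof of Theorem~\ref{main2}.} An interval of $L_0=2$ sites has $\tau=1$, so $\Pi_0(t)=0$ for $t<1$. Since $\Pi_k\le1$, it follows that $\Pi_0(t)\le t^s$ for all $s,t>0$. Lemma~\ref{step} and induction give
\begin{equation}\label{ind}
\Pi_k(t)\le A^kt^s,\qquad
A=\frac{C_0m}B\Big(\frac{1+3g/(2B)}K\Big)^s+\frac{4B}{K^s}.
\end{equation}
We now choose the parameters so that
\begin{equation}\label{goal}
\Pi_k(t)\le t^\sigma B^{-kr}\quad\text{for all } k,t,\qquad\text{with }0<\sigma\le\min\{\tfrac12,\gamma r\}.
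\end{equation}

In case (i), take $g\in(0,1]$ with $2+g<\sqrt{4+\lambda^2}$, and then $m$ so large that \eqref{par} holds. Let $B=(C_0m+4)^6$ and define $s>1$ by $(1+g/B)^s=B^{4/3}$. Then $K^s=B^{s+4/3}$ and $(1+3g/(2B))^s\le(1+g/B)^{3s/2}=B^2$. Therefore
$$
A\le(C_0m+4)B^{-s-1/3}=B^{-s-1/6}.
$$
Because $\Pi_k\le1$, we may raise the bound in \eqref{ind} to the power $1/(2s+\frac13)<1$. This gives \eqref{goal} with $r=\frac12$, $\gamma=6s/(6s+1)<1$, and $\sigma=\gamma/2$.

In case (ii), put
$$
B=\big\lceil(C_0+4)^{1/(1-r)}\big\rceil,\qquad s=\frac{6\log B}{\log\lambda},\qquad C_*=24\log(C_0+4).
$$
Then $2s\le\gamma$. If $s>\frac12$, then $\gamma>1$ and \eqref{tail} follows from \eqref{ball}. Otherwise $\lambda\ge B^{12}$, and we take $m=1$ and $g=\lambda^{1/3}-3>0$. The left side of \eqref{par} is at most $(3+g)^3=\lambda$, and $K^s\ge\lambda^{s/3}=B^2$. Hence $A\le(C_0+4)/B\le B^{-r}$, which gives \eqref{goal} with $\sigma=s$.

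To deduce \eqref{tail}, use Theorem~\ref{main1} with the single interval $I=[1,L_k]$, and note that
$$
\Big(1+\frac{4\tau^2}{T^2}\Big)^{-1}\le\min\Big\{1,\frac{T^2}{\tau^2}\Big\}
=\int_T^\infty\chi_{\{\tau\le t\}}\,\frac{2T^2}{t^3}\,dt.
$$
For $t\ge T$, comparison of Poisson kernels gives $\mu_{1/T}\le(t/T)\mu_{1/t}$. By \eqref{mono} with $\eta=1/t$, and by \eqref{goal},
$$
\int_0^1\sum_{n>L_k}a_\theta(n,T)\,d\theta\le4T\int_T^\infty\frac{\Pi_k(t)}{t^2}\,dt\le8\,T^\sigma B^{-kr}.
$$
The negative half-line is treated in the same way. For $N\ge2$, choose $k$ with $L_k\le N<L_{k+1}$. This proves \eqref{tail} with $C=16(2B)^r$, and the case $N<2$ is trivial.

Now suppose $\gamma<1$, and insert the bounds $P\le1$, \eqref{tail}, and \eqref{ball} into \eqref{mom}. The averaged moment is $O(T^{\gamma p})$ if $p<r$, and $O(T^{\gamma r+p-r+\varepsilon})$ for every $\varepsilon>0$ if $p\ge r$. Thus
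\begin{equation}\label{beta}
\bar\beta^+(p)\le\gamma+(1-\gamma)\max\{0,\,1-r/p\}.
\end{equation}
Markov's inequality and the Borel--Cantelli lemma give the same bound for almost every $\theta$ along the times $T=2^j$. It extends to all times because $a(n,T)\le2a(n,T')$ for $T\le T'\le2T$. It extends from rational $p$ to all $p$ by monotonicity. Case (i) yields the first bound in \eqref{cons}. Case (ii) with $r=\max\{p,\frac12\}$ yields the second, which follows from \eqref{ball} if $\gamma\ge1$.

Letting $\lambda\to\infty$ and then $r\to1$ in \eqref{beta} proves the upper bound in \eqref{limit}. For the lower bound, take $W=-\lambda v_0$. By (G1), the potential vanishes on $[-3T,3T]$ for an arc of phases of length at least $c/T$. The free amplitudes satisfy $|J_n(2t)|\le t^{|n|}/|n|!\le(e/3)^{|n|}$ for $|n|\ge3T$ and $t\le T$. By Duhamel's formula, for phases in this arc and $t\le T$ the wavepacket differs in norm from the free one by an amount exponentially small in $T$. The free wavepacket is ballistic, so the averaged moment is at least $c'T^{p-1}$ for large $T$. Hence $\bar\beta^-(p)\ge1-1/p$. \epf

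\section{\label{Sec7}Periodic and Quasi-Periodic Backgrounds}

In both parts of Theorem~\ref{main3} we have $W(n)=f(\zeta+n\nu)$ on a compact group, either $\Z/q\Z$ with $\nu=1$, or $\T^d$. Fix $E\in\R$. For a word $w$ of length $l\ge0$ over $\{0,1\}$, let $\tau[w](\zeta)$ be the crossing time of $[0,l+1]$ when the potential is $f(\zeta+n\nu)+\lambda w(n)$ for $1\le n\le l$. Its geometric mean with respect to Haar measure is
$$
y(w)=\exp\int\log\tau[w](\zeta)\,d\zeta\ \ge1.
$$
Geometric means are superadditive, by the inequality of arithmetic and geometric means, and Haar measure is translation invariant. So \eqref{super} and Lemma~\ref{flip}, with $E'=E$, give
\begin{equation}\label{words}
y(w\,e\,w')\ge y(w)+y(w'),\qquad y(w\,01\,w)\;y(w\,10\,w)\ge(4+\lambda^2)\,y(w)^2
\end{equation}
for all words $w,w'$ and every two-letter word $e$.

\begin{lemma}\label{growth}
Let $w_k=v_0(1)\cdots v_0(F_k-2)$ and $x=x(\lambda)$. Then $y(w_k)\ge x^{k-3}$ for all $k\ge1$ and $E\in\R$.
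\end{lemma}

\pf The words $s_k=v_0(1)\cdots v_0(F_k)$ obey $s_0=1$, $s_1=10$, and $s_{k+1}=s_ks_{k-1}$ \cite{su}. Thus $s_k=w_ke_k$ for $k\ge1$, where $e_k=10$ for odd $k$ and $e_k=01$ for even $k$. For $k\ge2$,
$$
w_{k+1}=w_ke_kw_{k-1}=w_{k-1}e_{k-1}w_k.
$$
The first identity is the recursion, and the second follows from it by induction, starting with $w_3=101$. Consequently,
$$
w_{k+2}=(w_ke_kw_k)\,e_k\,w_{k-1}=w_{k-1}\,e_{k+1}\,(w_ke_{k+1}w_k).
$$
By the second inequality in \eqref{words}, one of the two words in parentheses has $y\ge\sqrt{4+\lambda^2}\,y(w_k)$. The first inequality then gives
$$
y(w_{k+2})\ge\sqrt{4+\lambda^2}\;y(w_k)+y(w_{k-1}).
$$
The lemma is trivial for $k\le3$, and follows for all $k$ by induction and \eqref{cubic}. \epf

\noindent\textit{Proof of Theorem~\ref{main3}.} By \eqref{phason} and (G1), there is an arc $\mathcal A_k$ of length $1/(3F_k)$ such that $v_\theta$ spells $w_k$ on $[n+1,n+F_k-2]$ whenever $\theta+n\omega\in\mathcal A_k$. For such $n$,
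\begin{equation}\label{visit}
\tau_\theta\big(E,[n,n+F_k-1]\big)=\tau[w_k](\zeta+n\nu).
\end{equation}

(i) By Lemma~\ref{growth}, the right side of \eqref{visit} is at least $x^{k-3}$ for all $n$ in some residue class modulo $q$, which may depend on $E$ and $k$. By (G2), any $M$ consecutive multiples of $q\omega$ leave no gap longer than $2q/M$. Take $M=7qF_k$. Then any $7q^2F_k$ consecutive integers include an $n$ of that class with $\theta+n\omega\in\mathcal A_k$. Hence every interval of $L=8q^2F_k$ sites has crossing time at least $x^{k-3}$, at every energy.

Choose the least $k\ge3$ with $x^{k-3}\ge T$. Then $F_k\le\varphi^{k+1}\le\varphi^5T^{\alpha(\lambda)}$, so $L\le90q^2T^{\alpha(\lambda)}$. Theorem~\ref{main1} gives the stated estimate, and \eqref{mom} gives the bound on the exponents.

(ii) The constants below do not depend on $E$, $k$, $\theta$, or $\zeta$. The function $h=\tau[w_k]$ is the Euclidean norm of a vector of trigonometric polynomials of degree $O(F_k)$. By Bernstein's inequality, its Lipschitz constant is at most $CF_k\max h$. This implies $\int h\ge cF_k^{-d}\max h$, so the Lipschitz constant is at most $C'F_k^{d+1}\int h$. We can therefore partition $\T^d$ into cubes $U$ of side $\varepsilon\asymp F_k^{-d-1}$ such that
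$$
\sum_U\varepsilon^d\inf_Uh\ge\frac12\int h\ge\frac12\,x^{k-3}.
$$
The last step uses Jensen's inequality and Lemma~\ref{growth}.

Since $(\omega,\nu)$ is Diophantine, the Erd\H{o}s--Tur\'an--Koksma inequality \cite{KN} provides $\delta\in(0,1)$ with the following property. Among any $N$ consecutive points $(\theta+n\omega,\zeta+n\nu)$, the proportion lying in a given box differs from its volume by at most $CN^{-\delta}$.

Put $\kappa=\delta/(d^2+d+1)$. For large $N$, let $k$ be maximal with $F_k\le c_1N^\kappa$, where $c_1>0$ is a small constant. Each box $\mathcal A_k\times U$ is then visited at least $N\varepsilon^d/(6F_k)$ times. By (G1), distinct visits to $\mathcal A_k$ are more than $F_k$ apart, so the intervals in \eqref{visit} are disjoint. It follows from \eqref{super} that every interval $J$ of $2N$ sites satisfies
$$
\tau_\theta(E,J)\ge\frac{N\,x^{k-3}}{12F_k}\ge c\,N^{1+\kappa(\alpha(\lambda)^{-1}-1)}\qquad\text{for all }E.
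$$
Theorem~\ref{main1} and \eqref{mom} complete the proof. \epf

\end{document}
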